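# Komlós–Major–Tusnády rates for the empirical process of augmented GARCH sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hörmann (2008) approximated the sequential empirical process of an augmented GARCH(1,1) sequence by a Kiefer process with error $o(T^{1/2}(\log T)^{-\alpha})$, assuming more than ten logarithmic moments and a smooth innovation law. Later work reached $T^{1/3}$, up to logarithms, under absolute regularity. We obtain the error $O(T^{1/\mu}\log^4T)$ under $\mu>2$ logarithmic moments, and $O(\log^5T)$ under a power moment of any positive order. Both rates are optimal up to logarithmic factors. They require no smoothness or mixing assumption, and they extend to joint empirical distribution functions in every dimension. The main tool is a dimension-free Gaussian coupling for sums of bounded random vectors.

## 1. Introduction

### 1.1 Setting

Let $(\varepsilon_k)_{k\in\mathbb Z}$ be i.i.d., let $c,g$ be real Borel functions, and put
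$$L=\log\big(1+|c(\varepsilon_0)|+|g(\varepsilon_0)|\big).$$
We assume the usual stationarity conditions $EL<\infty$ and $-\infty\le E\log|c(\varepsilon_0)|<0$. Then
$$X_k=\sum_{i\ge1}g(\varepsilon_{k-i})\prod_{1\le j<i}c(\varepsilon_{k-j})$$
converges almost surely and solves $X_k=c(\varepsilon_{k-1})X_{k-1}+g(\varepsilon_{k-1})$; see [10, Theorem 1]. The observations are
$$y_k=H(X_k,\varepsilon_k),$$
where $H$ is real and Borel, and $x\mapsto H(x,z)$ is monotone for each $z$. This includes both families studied in [10]: polynomial GARCH, with $H(x,z)=z(x^+)^{\nu}$ and $\nu>0$, and exponential GARCH, with $H(x,z)=ze^{x/2}$.

For a stationary sequence $(Y_k)$ in $\mathbb R^d$ with distribution function $F$ and marginals $F_i$, set
$$\xi_k(x)=1\{Y_k\le x\}-F(x),\qquad R(x,t)=\sum_{1\le k\le t}\xi_k(x),\qquad \Gamma(x,x')=\sum_{k\in\mathbb Z}E\,\xi_0(x)\xi_k(x').$$
Inequalities between vectors are coordinatewise. Let $\rho(x,x')=\sum_i|F_i(x_i)-F_i(x_i')|$.

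A *Kiefer process* is a centered Gaussian process $K(x,t)$ with covariance $(t\wedge t')\Gamma(x,x')$ whose paths are uniformly continuous for $\rho(x,x')+|t-t'|$ on bounded time intervals. Given a coupling of $R$ and $K$, write
$$\mathcal E(T)=\sup_{0\le t\le T}\ \sup_{x\in\mathbb R^d}|R(x,t)-K(x,t)|.$$

### 1.2 Previous results

Hörmann [10] proved a functional CLT, a Berry–Esseen bound, and a strong approximation of the empirical process. Optimal rates for the first two problems have since been obtained by Berkes, Liu and Wu [4] and by Jirak [11, 12]. For the third, the best results I know are the following.

- **Hörmann [10, Theorems 9 and 10]**, using Berkes, Hörmann and Schauer [3], proves $\mathcal E(T)=o(T^{1/2}(\log T)^{-\alpha})$ for $d=1$ and some $\alpha>0$. He assumes that $\varepsilon_0$ has a Hölder distribution function and a logarithmic moment, and that the volatility has a negative moment. In addition, $c(\varepsilon_0)$ and $g(\varepsilon_0)$ must have $\mu>10$ logarithmic moments (polynomial case) or $\mu>10$ power moments (exponential case).
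- **Dedecker, Merlevède and Rio [6]** prove $\mathcal E(T)=O(T^{1/2-\epsilon})$ for $d=1$, with an explicit $\epsilon<1/22$, under a dependence condition on indicators of half-lines.
- **Dedecker, Merlevède and Rio [7]** prove $\mathcal E(T)=O(T^{1/p}(\log T)^{\lambda(d)})$ for absolutely regular sequences in $\mathbb R^d$ whose coefficients decay faster than $n^{1-p}$, with $2<p\le3$. This gives the exponent $1/3$ even under geometric mixing.

For i.i.d. data, polylogarithmic errors are classical for $d=1$ [14] and, at a fixed sample size, for the uniform law on the square [19]. For i.i.d. data in general dimension, the best exponent I know is again the $1/3$ of [7].

### 1.3 New results

**Theorem 1.** Fix $d\ge1$ and let $Y_k=(y_k,\dots,y_{k-d+1})$. In cases (a) and (b) the series $\Gamma$ converges absolutely, and an extension of the probability space carries a Kiefer process with the stated error.

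**(a)** If $EL^\mu<\infty$ for some $\mu>2$, then $\mathcal E(T)=O(T^{1/\mu}(\log T)^{d+3})$ a.s.

**(b)** If $E|c(\varepsilon_0)|^\kappa+E|g(\varepsilon_0)|^\kappa<\infty$ for some $\kappa>0$, then $\mathcal E(T)=O((\log T)^{d+4})$ a.s.

**(c)** Let $d=1$. For each $\mu>2$ there is an ordinary GARCH(1,1) sequence with $EL^\mu<\infty$ such that, for every coupling,
$$\limsup_{T\to\infty}\frac{\mathcal E(T)}{T^{1/\mu}/\log T}>0\quad\text{a.s.}$$
For ordinary GARCH(1,1) with Gaussian innovations, no coupling gives $\mathcal E(T)=o(\log T)$ a.s.

With $d=1$ and the change of variable $s=F(x)$, parts (a) and (b) strengthen Theorems 9 and 10 of [10] in both hypothesis and conclusion. Discrete innovations and IGARCH are allowed. I do not claim that the powers of the logarithm are optimal.

The upper bounds come from a general theorem. Let $Y_k\in\mathbb R^d$ be a fixed measurable function of $(\varepsilon_k,\varepsilon_{k-1},\dots)$, where the i.i.d. innovations take values in a Polish space. Say that $(Y_k)$ has *brackets of size $\delta(m)$* if, for every $m\ge1$, there are random vectors $Y^-\le Y^+$, depending only on $\varepsilon_0,\dots,\varepsilon_{-m+1}$, such that
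$$P(Y^-\le Y_0\le Y^+)\ge1-\delta(m),\qquad \max_i\sup_{s\in\mathbb R}P(Y_i^-\le s<Y_i^+)\le\delta(m).\tag{1}$$

**Theorem 2.** Suppose $(Y_k)$ has brackets of size $\delta(m)$. In each case below $\Gamma$ converges absolutely, and there is a Kiefer process with the stated almost sure error.

**(a)** If $\delta(m)=Cm^{1-\mu}$ with $\mu>2$, then $\mathcal E(T)=O(T^{1/\mu}(\log T)^{d+3})$.

**(b)** If $\delta(m)=Ce^{-\kappa m}$ with $\kappa>0$, then $\mathcal E(T)=O((\log T)^{d+4})$.

**(c)** If $\delta(m)=0$ for all large $m$, then $\mathcal E(T)=O((\log T)^{d+3})$.

Part (c) covers i.i.d. vectors with an arbitrary law in any dimension. Theorem 2 rests on the following coupling. Below, $|\cdot|$ is the Euclidean norm and $\|\cdot\|_p$ is the $L^p$ norm.

**Theorem 3.** Let $n\ge2$, let $\eta_0,\dots,\eta_n$ be independent, and let $S=\sum_{i=1}^nf_i(\eta_{i-1},\eta_i)$. Suppose the summands are centered vectors of norm at most $B$ in a Euclidean space. For every $p\ge\max(2,\log n)$ there is a coupling of $S$ with $G\sim N(0,\operatorname{Cov}S)$ such that
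$$\|\langle\theta,S-G\rangle\|_p\le CBp\,(\log n)\,|\theta|\qquad\text{for all vectors }\theta.\tag{2}$$
The constant $C$ is absolute.

The point is that one coupling works in every direction, whatever the dimension and covariance. Euclidean Wasserstein bounds such as Zhai's [20] control only an average over directions.

**Sources of ideas.** Chatterjee [5] obtained one-dimensional strong embeddings from Stein kernels of smoothed sums. Transport along the heat flow is due to Otto and Villani [17]; see also Kim and Milman [13]. Ledoux, Nourdin and Peccati [15] bounded its velocity by a Stein kernel. Conditioning on alternate blocks comes from [4], and the dyadic factorization in Section 3 is standard in discrepancy theory [16]. The main new ingredients are the explicit kernel (4) and the directional estimate obtained from it by adding isotropic noise.

Auxiliary notation is local to each section.

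## 2. Proof of Theorem 3

In this section $C$ denotes absolute constants.

### 2.1 Replacing a segment by its endpoints

**Lemma 4.** Let $Z$ be a standard Gaussian vector. There is a measurable function $w(h,z)$, defined for $|h|\le1$, such that $|w|\le2$,
$$|w(h,z)+w(-h,z)-1|\le e^{-1/|h|^2},$$
and, for every bounded Borel function $f$,
$$\int_0^1Ef(Z+sh)\,ds=E\big[f(Z+h)\,w(h,Z)+f(Z)\,w(-h,Z)\big].\tag{3}$$

*Proof.* Put $w(0,z)=1/2$. Now let $a=|h|\in(0,1]$, and let $\varphi$ and $\bar\Phi$ be the standard normal density and upper tail. By Poisson summation,
$$\vartheta(z):=a\sum_{k\in\mathbb Z}\varphi(z+ka)=1+2\sum_{k\ge1}e^{-2\pi^2k^2/a^2}\cos(2\pi kz/a).$$
So $\vartheta$ is even and $a$-periodic, and $|\vartheta-1|\le\frac a{10}e^{-1/a^2}$. Define
$$\psi(z)=\frac{\bar\Phi(z)}a-\frac1{\vartheta(z)}\sum_{k\ge1}\varphi(z+ka).$$
From $\bar\Phi(-z)=1-\bar\Phi(z)$ and the definition of $\vartheta$ we get
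$$\psi(-z)=\frac1{\vartheta(z)}\sum_{k\ge0}\varphi(z+ka)-\frac{\bar\Phi(z)}a.$$
Hence
$$\psi(z)+\psi(-z)=\frac{\varphi(z)}{\vartheta(z)},\qquad \psi(z-a)+\psi(-z)=\frac{\bar\Phi(z-a)-\bar\Phi(z)}a=\int_0^1\varphi(z-sa)\,ds.$$

For $z\ge0$ we have $\bar\Phi(z)\le2\varphi(z)$ and, by monotonicity of $\varphi$,
$$\sum_{k\ge1}\varphi(z+ka)\le\frac{\bar\Phi(z)}a\le\sum_{k\ge0}\varphi(z+ka).$$
Thus $\vartheta(z)|\psi(\pm z)|\le\varphi(z)+|\vartheta(z)-1|\bar\Phi(z)/a\le1.2\,\varphi(z)$. It follows that $|\psi|\le2\varphi$ on $\mathbb R$.

Set $w(h,z)=(\psi/\varphi)(\langle h,z\rangle/a)$. The first identity for $\psi$ gives the bound on $w(h,z)+w(-h,z)-1$. The second gives (3), after conditioning on the component of $Z$ orthogonal to $h$. ∎

### 2.2 A conditional coupling

**Proposition 5.** Let $n\ge2$ and $p\ge\max(2,\log n)$. Let $\omega_0,\dots,\omega_n,\eta_1,\dots,\eta_n$ be independent, and write $\omega=(\omega_j)$. Suppose the vectors $\zeta_j=\chi_j(\omega_{j-1},\eta_j,\omega_j)$ satisfy $E[\zeta_j\mid\omega]=0$ and $|\zeta_j|\le B$. Put $S=\sum_{j=1}^n\zeta_j$, and let $Z$ be an independent standard Gaussian vector. Then some measurable function $G$ of $(\omega,S,Z)$ has law $N(0,\operatorname{Cov}S)$, is independent of $\omega$, and satisfies (2).

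*Proof.* By scaling, assume $B=1/(2\sqrt p)$. We must then bound the left side of (2) by $C\sqrt p\,(\log n)|\theta|$.

Let $(\eta_j')$ be an independent copy of $(\eta_j)$, and set
$$\zeta_j'=\chi_j(\omega_{j-1},\eta_j',\omega_j),\quad h_j=\zeta_j-\zeta_j',\quad \Sigma=\operatorname{Cov}S,\quad A=I+\Sigma,\quad V=S+Z.$$
Then $|h_j|^2\le1/p$, $\Sigma=\frac12\sum_jEh_jh_j^{\mathsf T}$, and $I\preceq A\preceq(1+n)I$. Define
$$\tau=I+\sum_jw(h_j,Z)\,h_jh_j^{\mathsf T}.\tag{4}$$
Write $E_\omega$ for conditional expectation given $\omega$.

**Step 1: $\tau$ is a Stein kernel.** We claim that for every vector $u$ and every smooth compactly supported $f$,
$$E_\omega[\langle u,V\rangle f(V)]=E_\omega\langle\tau u,\nabla f(V)\rangle.\tag{5}$$
Given $\omega$, the vector $\zeta_j'$ is centered and independent of $V$. Exchanging $\eta_j$ and $\eta_j'$ preserves the conditional law and sends $(V,h_j,Z)$ to $(V-h_j,-h_j,Z)$. Therefore
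$$\begin{aligned}
E_\omega[\langle u,\zeta_j\rangle f(V)]
&=\tfrac12E_\omega\big[\langle u,h_j\rangle\,(f(V)-f(V-h_j))\big]\\
&=\tfrac12E_\omega\Big[\langle u,h_j\rangle\int_0^1\langle h_j,\nabla f(V-h_j+sh_j)\rangle\,ds\Big]\\
&=\tfrac12E_\omega\big[\langle u,h_j\rangle\,\big\langle h_j,\ w(h_j,Z)\nabla f(V)+w(-h_j,Z)\nabla f(V-h_j)\big\rangle\big]\\
&=E_\omega\big[w(h_j,Z)\langle u,h_j\rangle\langle h_j,\nabla f(V)\rangle\big].
\end{aligned}$$
The third line is (3), applied conditionally on everything except $Z$. The fourth uses the exchange again. Summing over $j$ and adding the Gaussian identity $E_\omega[\langle u,Z\rangle f(V)]=E_\omega\langle u,\nabla f(V)\rangle$ gives (5).

**Step 2: $\tau$ is close to $A$.** We claim that
$$\big\|\,|(\tau-A)u|\,\big\|_p\le C|A^{1/2}u|.\tag{6}$$
We use Pinelis's inequality [18, Theorem 4.1]: independent centered Hilbert-space vectors $W_j$ with $|W_j|\le M$ satisfy, for $p\ge2$,
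$$\Big\|\,\big|\sum W_j\big|\,\Big\|_p\le C\Big(\sqrt p\,\Big(\sum E|W_j|^2\Big)^{1/2}+pM\Big).$$

Let $T_j=w(h_j,Z)\langle h_j,u\rangle h_j$. Given $Z$, the $T_j$ with even $j$ are independent, and so are those with odd $j$. Moreover,
$$|T_j|\le\frac{2|u|}p,\qquad \sum_jE[|T_j|^2\mid Z]\le\frac4p\sum_jE\langle h_j,u\rangle^2=\frac8p|\Sigma^{1/2}u|^2.$$
So the $L^p$ norm of $|\sum_j(T_j-E[T_j\mid Z])|$ is at most $C(|\Sigma^{1/2}u|+|u|)$.

Each $h_j$ is symmetric and independent of $Z$. Hence
$$E[T_j\mid Z]=\tfrac12E\big[(w(h_j,Z)+w(-h_j,Z))\langle h_j,u\rangle h_j\mid Z\big].$$
Lemma 4 now gives $|\sum_jE[T_j\mid Z]-\Sigma u|\le ne^{-p}|u|\le|u|$. This proves (6).

**Step 3: the score is nearly linear.** Let $Z'$ be another independent standard Gaussian vector, and put $V_t=V+\sqrt t\,Z'$. Let $q_t$ be the conditional density of $V_t$ given $\omega$. Write $s_t=\nabla\log q_t$ and $A_t=A+tI$. By (5) and integration by parts,
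$$E_\omega[\langle u,V_t\rangle f(V_t)]=E_\omega\langle(\tau+tI)u,\nabla f(V_t)\rangle,$$
$$E_\omega[\langle A_tu,s_t(V_t)\rangle f(V_t)]=-E_\omega\langle A_tu,\nabla f(V_t)\rangle.$$
For $t>0$, the right sides add up to
$$E_\omega\langle(\tau-A)u,\nabla f(V_t)\rangle=t^{-1/2}E_\omega[\langle(\tau-A)u,Z'\rangle f(V_t)].$$
Since $f$ is arbitrary,
$$\langle u,V_t+A_ts_t(V_t)\rangle=t^{-1/2}E[\langle(\tau-A)u,Z'\rangle\mid\omega,V_t].$$
Jensen's inequality, the independence of $Z'$ and $\tau$, and (6) give
$$\|\langle u,V_t+A_ts_t(V_t)\rangle\|_p\le C\sqrt{p/t}\;|A^{1/2}u|.\tag{7}$$

**Step 4: transport.** We have
$$s_t(y)=\frac{E[S\mid\omega,V_t=y]-y}{1+t},\qquad \nabla s_t(y)=\frac{\operatorname{Cov}(S\mid\omega,V_t=y)}{(1+t)^2}-\frac I{1+t}.$$
As $S$ is bounded, $s_t$ is smooth and uniformly Lipschitz in $y$. So the equation
$$\dot U_t=-\tfrac12s_t(U_t),\qquad U_0=V,$$
has a global solution, measurable in $(\omega,V)$. The heat equation $\partial_tq_t=\frac12\operatorname{div}(q_ts_t)$ is the continuity equation of this flow. By Liouville's formula, $(\omega,U_t)$ therefore has the law of $(\omega,V_t)$.

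Put $G_t=A^{1/2}A_t^{-1/2}U_t$ and $u_t=A^{1/2}A_t^{-3/2}\theta$. Then $G_0=V$ and
$$\frac d{dt}\langle\theta,G_t\rangle=-\tfrac12\langle u_t,U_t+A_ts_t(U_t)\rangle.$$
The spectrum of $A$ lies in $[1,1+n]$, so
$$|A^{1/2}u_t|\le\min\{(1+t)^{-1/2},(1+n)t^{-3/2}\}\,|\theta|.$$
Apply (7) and split the integral at $1$ and $1+n$. This yields
$$\int_0^\infty\Big\|\frac d{dt}\langle\theta,G_t\rangle\Big\|_p\,dt\le C\sqrt p\,\big(3+\log(1+n)\big)|\theta|.$$
Thus $G_\infty=\lim_{t\to\infty}G_t$ exists a.s., and $\|\langle\theta,V-G_\infty\rangle\|_p\le C\sqrt p\,(\log n)|\theta|$.

Given $\omega$, the vector $G_t$ has the law of $A^{1/2}A_t^{-1/2}(V+\sqrt tZ')$, which tends to $N(0,A)$. Hence $G_\infty\sim N(0,A)$, and it is independent of $\omega$.

Finally set $G=\Sigma^{1/2}A^{-1/2}G_\infty$. The operator norm of $A^{1/2}-\Sigma^{1/2}$ is at most 1. So both $\langle\theta,G_\infty-G\rangle$ and $\langle\theta,V-S\rangle$ are centered Gaussian with variance at most $|\theta|^2$. The triangle inequality completes the proof. ∎

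### 2.3 Deduction of Theorem 3

Let $\omega=(\eta_0,\eta_2,\eta_4,\dots)$. Set $f_i=0$ for $i\notin\{1,\dots,n\}$, adding dummy variables where needed. Write $S=S'+S''$, where
$$S'=E[S\mid\omega]=\sum_jE[f_{2j}+f_{2j+1}\mid\eta_{2j}],\qquad S''=\sum_j\big(f_{2j-1}+f_{2j}-E[f_{2j-1}+f_{2j}\mid\omega]\big).$$
Each sum has at most $n$ nonzero terms, of norm at most $4B$.

Proposition 5 couples $S''$ with a Gaussian vector $G''$ independent of $\omega$. The terms of $S'$ are independent and centered, so the proposition also applies to $S'$, with trivial conditioning. It gives a Gaussian vector $G'$ that is a function of $S'$ and fresh noise. Thus $G'$ and $G''$ are independent. Since $\operatorname{Cov}S=\operatorname{Cov}S'+\operatorname{Cov}S''$, the vector $G=G'+G''$ has the required law and satisfies (2). ∎

## 3. Proof of Theorem 2

Constants may now depend on $d$ and on the function $\delta$. In cases (b) and (c) put $\mu=3$, so that $\delta(m)\le Cm^{1-\mu}$ in all cases. Let $\mathcal F_k=\sigma(\varepsilon_j:j\le k)$.

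For a given $m$, let $Y_k^\pm$ be the shifts of the brackets in (1). Let $B_k$ be the event that $Y_k^-\le Y_k\le Y_k^+$ fails. Put
$$\xi_k^m(x)=1\{Y_k^+\le x\}-P(Y_0^+\le x).$$

### 3.1 Covariances

By (1), $\|\xi_k(x)-\xi_k^m(x)\|_1\le2(d+1)\delta(m)$. The variable $\xi_k^k(x)$ is centered and independent of $\mathcal F_0$. So for bounded $\mathcal F_0$-measurable $W$ and $k\ge1$,
$$|E\,W\xi_k(x)|\le C\|W\|_\infty\,\delta(k).\tag{8}$$
In particular, $\Gamma$ converges absolutely.

For a sequence $\zeta$ in the linear span of the sequences $\xi(x)$ and $\xi^m(x)$, define
$$v(\zeta)=\sum_{k\in\mathbb Z}E\zeta_0\zeta_k=\lim_{n\to\infty}\frac1nE\Big(\sum_{k=1}^n\zeta_k\Big)^2.$$
This is a nonnegative quadratic form. Let $\gamma=(\mu-2)/(\mu-1)\in(0,1)$. We bound each covariance either by an $L^\infty$–$L^1$ estimate or by (8), and obtain
$$v(\xi(x)-\xi(x'))\le C\rho(x,x')+C\sum_{k\ge1}\min\{\rho(x,x'),\delta(k)\}\le C\rho(x,x')^\gamma,\tag{9}$$
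$$v(\xi(x)-\xi^m(x))\le C\Delta(m),\qquad \Delta(m):=m\delta(m)+\sum_{k\ge m}\delta(k).\tag{10}$$
In (10) we also used that $\xi_k^m(x)$ is independent of $\mathcal F_0$ for $k\ge m$.

By (9), a centered Gaussian process with covariance $(t\wedge t')\Gamma$ satisfies
$$E(K(x,t)-K(x',t'))^2\le C\big(n\rho(x,x')^\gamma+|t-t'|\big)\qquad(t,t'\le n).$$
The space $(\mathbb R^d,\rho)$ is covered by $O(r^{-d})$ balls of radius $r\le1$. Hence the covering numbers of $\mathbb R^d\times[0,n]$ in the canonical metric of $K$ are at most $(Cn/r)^C$. By Dudley's entropy theorem, a Kiefer process exists.

Let $N=\lceil n^{1/\gamma}\rceil\ge n$. Pairs with $\rho(x,x')\le d/N$ and $|t-t'|\le1$ are at canonical distance at most $C$. Dudley's bound and Gaussian concentration therefore show that, with probability at least $1-1/n$,
$$\sup\big\{|K(x,t)-K(x',t')|:\ \rho(x,x')\le d/N,\ |t-t'|\le1,\ t,t'\le n\big\}\le C\sqrt{\log n}.\tag{11}$$

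Next we use Gordin's martingale decomposition [8]. Put
$$Q_k^m(x)=\sum_{j=1}^{m-1}E[\xi_{k+j}^m(x)\mid\mathcal F_k],\qquad D_k^m(x)=\xi_k^m(x)+Q_k^m(x)-Q_{k-1}^m(x).$$
Then $|Q_k^m|\le m$, and the $D_k^m(x)$ are stationary martingale differences. Their partial sums differ from those of $\xi_k^m(x)$ by at most $2m$. Consequently
$$\|D_0^m(x)-D_0^{m'}(x)\|_2^2=v(\xi^m(x)-\xi^{m'}(x)).$$
By (10), the $D_k^m(x)$ converge in $L^2$ to stationary martingale differences $D_k(x)$, with
$$\|D_0(x)-D_0^m(x)\|_2^2\le C\Delta(m),\qquad ED_0(x)D_0(x')=\Gamma(x,x').$$

For integer $t$ define
$$M(x,t)=\sum_{1\le k\le t}D_k(x),\qquad R^m(x,t)=\sum_{m\le k\le t}\xi_k^m(x).$$
The process $M$ has the covariance of $K$ at integer times. For $t\le n$, the variable $R^m(x,t)$ depends only on $\varepsilon_1,\dots,\varepsilon_n$, and
$$\|M(x,t)-R^m(x,t)\|_2\le3m+C\sqrt{n\Delta(m)}.\tag{12}$$

### 3.2 A finite horizon

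Choose $m=m(n)$ to be $\lceil n^{1/\mu}\rceil$ in case (a), $\lceil2\kappa^{-1}\log n\rceil$ in case (b), and a large constant in case (c). In every case,
$$n\delta(m)\le Cm,\qquad n\Delta(m)\le Cm^2.\tag{13}$$

**Proposition 6.** For $n\ge4$ there is a Kiefer process on $\mathbb R^d\times[0,n]$ that is a measurable function of $\varepsilon_1,\dots,\varepsilon_n$ and of a uniform variable independent of $(\varepsilon_k)$, and that satisfies
$$P\big(\mathcal E(n)>Cm(\log n)^{d+3}\big)\le C(\log n)^{-2}.$$

*Proof.* It suffices to treat large $n$. For each $i$, partition $\mathbb R$ into the at most $N+1$ intervals, called cells, on which $\lfloor NF_i\rfloor$ is constant. Choose a point in each cell, and let $\mathcal X\subset\mathbb R^d$ be the product grid. Let $\pi x\in\mathcal X$ be the grid point whose coordinates lie in the same cells as those of $x$. Then $\rho(x,\pi x)\le d/N$. The set $\mathcal G=\mathcal X\times\{1,\dots,n\}$ has at most $n^C$ elements.

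**Step 1: discretization.** For a cell $J$ of coordinate $i$, let
$$A_k(i,J)=\{Y_{k,i}^-\le s\text{ and }Y_{k,i}^+>s'\text{ for some }s,s'\in J\}.$$
Fix $s'\le s$ in $J$. Outside $B_k$, distinguish the cases $Y_{k,i}\le s'$, $s'<Y_{k,i}\le s$ and $Y_{k,i}>s$. Then (1) gives
$$P(Y_{k,i}^-\le s,\ Y_{k,i}^+>s')\le3\delta(m)+1/N.$$
Since $A_k(i,J)$ is an increasing countable union of such events, it obeys the same bound.

If $1\{Y_k\le x\}\ne1\{Y_k^+\le\pi x\}$, then either $B_k$ occurs, or $A_k(i,J)$ occurs for some $i$ and the cell $J$ containing $x_i$. By (13), for all $x$ and all integers $t\le n$,
$$|R(x,t)-R^m(\pi x,t)|\le Cm+\sum_{k=1}^n1_{B_k}+d\max_{i,J}\sum_{k=1}^n1_{A_k(i,J)}.$$

The first sum has mean at most $Cm$. It exceeds $m\log^2n$ with probability at most $C(\log n)^{-2}$.

Split each of the other sums according to $k\bmod m$. Each part is binomial with mean at most $C$, so it exceeds $\lambda$ with probability at most $Ce^{-\lambda}$. There are at most $d(N+1)m$ parts. Taking $\lambda=C\log n$, we conclude that with probability at least $1-C(\log n)^{-2}$,
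$$\sup_x\max_{1\le t\le n}|R(x,t)-R^m(\pi x,t)|\le Cm\log^2n.\tag{14}$$

**Step 2: factorization.** Given thresholds $s_1<\dots<s_q$, let $r=\lceil\log_2q\rceil$. Consider vectors indexed by the dyadic subintervals of $\{1,\dots,2^r\}$.

Let $\alpha(y)$ be the indicator vector of the intervals containing $\min\{j:y\le s_j\}$, with $\alpha(y)=0$ if $y>s_q$. Let $\beta(s_j)$ be the indicator vector of a partition of $\{1,\dots,j\}$ into at most $r+1$ dyadic intervals. Then $\langle\alpha(y),\beta(s_j)\rangle=1\{y\le s_j\}$, and both vectors have norm at most $\sqrt{r+1}$.

Take tensor products over the $d$ space coordinates and the time coordinate. We obtain vectors $\alpha(y,k)$ and $\beta(x,t)$, of norm at most $C(\log n)^{(d+1)/2}$, with
$$\langle\alpha(y,k),\beta(x,t)\rangle=1\{y\le x,\ k\le t\}\qquad\text{for }(x,t)\in\mathcal G.$$
Hence $R^m(x,t)=\langle\beta(x,t),S\rangle$ on $\mathcal G$, where
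$$S=\sum_{k=m}^n\big(\alpha(Y_k^+,k)-E\alpha(Y_k^+,k)\big).$$

**Step 3: Gaussian coupling.** Let $\eta_i=(\varepsilon_{(i-1)m+1},\dots,\varepsilon_{im})$. The terms of $S$ with $(i-1)m<k\le im$ depend only on $(\eta_{i-1},\eta_i)$. So Theorem 3 applies with $B=Cm(\log n)^{(d+1)/2}$.

Take $p=\log(n\,\#\mathcal G)\le C\log n$. A random variable exceeds $e$ times its $L^p$ norm with probability at most $e^{-p}$. Therefore, with probability at least $1-1/n$,
$$\max_{\mathcal G}|R^m(x,t)-\langle\beta(x,t),G\rangle|\le Cm(\log n)^{d+3}.\tag{15}$$

**Step 4: correcting the covariance.** Let $(\tilde G,\tilde K)$ be a centered Gaussian family on $\mathcal G$ with the same joint covariance as $(R^m,M)$. Then $\tilde G$ has the law of $(\langle\beta(x,t),G\rangle)_{\mathcal G}$, and $\tilde K$ has the law of a Kiefer process restricted to $\mathcal G$. By (12) and (13), each coordinate of $\tilde G-\tilde K$ has standard deviation at most $Cm$. So with probability at least $1-1/n$,
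$$\max_{\mathcal G}|\tilde G-\tilde K|\le Cm\sqrt{\log n}.\tag{16}$$

Glue the couplings of Steps 3 and 4 along their common marginal, and extend $\tilde K$ to a Kiefer process $K$ using its conditional law. This is legitimate because all the spaces involved are Polish. In particular, $K$ lies in the space of uniformly continuous functions on a totally bounded pseudometric space. For the same reason, $K$ can be realized as a function of $\varepsilon_1,\dots,\varepsilon_n$ and an independent uniform variable.

Combining (11), (14), (15) and (16) proves the proposition. ∎

### 3.3 Concatenation

For $r\ge2$ let $n_r=2^r$ in case (a), and $n_r=2^{2^r}$ in cases (b) and (c). Divide time into consecutive blocks of lengths $n_r$. Apply Proposition 6 to each block, using independent uniform variables.

The resulting Kiefer processes depend on disjoint sets of innovations, so they are independent. Using them as successive increments defines a Kiefer process on $\mathbb R^d\times[0,\infty)$.

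Since $\sum_r(\log n_r)^{-2}<\infty$, the Borel–Cantelli lemma shows that almost surely, for $T$ in block $r$,
$$\mathcal E(T)\le O(1)+C\sum_{j\le r}m(n_j)(\log n_j)^{d+3}=O\big(m(n_r)(\log n_r)^{d+3}\big).$$
For $r\ge3$ we have $n_r\le2T$ in case (a), and $n_r\le T^2$ otherwise. Theorem 2 follows. ∎

## 4. Proof of Theorem 1(a) and (b)

Call a sequence indexed by $m$ *small* if it is $O(m^{1-\mu})$ in case (a), or decays exponentially in case (b). By Theorem 2, it suffices to construct brackets of small size.

Write $c_j=c(\varepsilon_{-j})$, $g_j=g(\varepsilon_{-j})$ and $L_j=\log(1+|c_j|+|g_j|)$. Put
$$\Psi_j(x)=c_jx+g_j,\qquad \Pi_j=c_1\cdots c_j,\qquad X^{(j)}=\Psi_1\circ\dots\circ\Psi_j(0).$$
Then
$$X_0=X^{(m)}+\Pi_mX_{-m},\qquad 1+|\Psi_j(x)|\le e^{L_j}(1+|x|).\tag{17}$$

We use the following fact. If $\zeta_j=\zeta(\varepsilon_{-j})$ and $|\zeta_j|\le C(1+L_j)$, then for every $\epsilon>0$,
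$$P\Big(\sup_{j\ge m}\Big|\frac1j\sum_{i=1}^j\zeta_i-E\zeta_1\Big|>\epsilon\Big)\ \text{ is small.}\tag{18}$$
In case (b) this follows from Chernoff's bound. In case (a), the Baum–Katz theorem [2] says that these probabilities are summable against $m^{\mu-2}$. They decrease in $m$, so they are $O(m^{1-\mu})$.

### 4.1 An interval containing $X_0$

Apply (18) to $\max(\log|c_j|,-b_0)$, with $b_0$ so large that its mean is negative. We obtain $a>0$ such that $|\Pi_j|\le e^{-2aj}$ for all $j\ge m$, outside an event of small probability.

Outside another such event, $L_{j+1}\le aj$ for all $j\ge m$, and $L_1+\dots+L_m\le(EL+1)m$. Here we use Markov's inequality with a union bound, and (18). When all these bounds hold, (17) gives
$$|X_0|\le|X^{(m)}|+\sum_{j\ge m}|\Pi_j||g_{j+1}|\le e^{(EL+1)m}+C.$$
Rescaling $m$ shows that $P(|X_0|>r_m)$ is small, where $r_m=e^{am/4}$. Define
$$I_m=X^{(m)}+\Pi_m[-r_m,r_m],$$
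except that if $X_0$ is a.s. constant we let $I_m$ be that single point. The interval $I_m$ depends only on $\varepsilon_{-1},\dots,\varepsilon_{-m}$. By (17) and stationarity,
$$P(X_0\notin I_m)\ \text{ is small.}\tag{19}$$

### 4.2 The interval avoids any given point

The next lemma replaces the smoothness assumptions of [10].

**Lemma 7.** The sequence $\sup_xP(x\in I_m\text{ and }I_m\text{ is not a single point})$ is small.

*Proof.* This is trivial if $X_0$ is constant. If $P(c_1=0)>0$, the probability is at most $P(c_1\ne0)^m$. So assume that $X_0$ is not constant and that $c_1\ne0$ a.s.

*The law of $X_0$ has no atoms.* This is due to Grincevičius [9], and we recall the argument. Otherwise, let $\mathcal A$ be the finite set of atoms of maximal mass. We have $X_0=\Psi_1(X_{-1})$, where $X_{-1}$ is independent of $\Psi_1$ and distributed as $X_0$. Maximality forces $\Psi_1^{-1}(\mathcal A)=\mathcal A$ a.s. Hence every $\Psi_j$ a.s. fixes the arithmetic mean $\bar x$ of $\mathcal A$. Then $\bar x=X^{(m)}+\Pi_m\bar x\to X_0$, a contradiction.

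*The inverse chain.* Fix $x$, and define the Markov chain
$$z_0=x,\qquad z_j=\Psi_j^{-1}(z_{j-1})=\frac{x-X^{(j)}}{\Pi_j}.$$
Then $x\in I_m$ if and only if $|z_m|\le r_m$. Let $V(z)=\log(1+|z|)$. By (17),
$$V(z_j)-V(z_{j-1})\ge-L_j.\tag{20}$$

We claim that
$$\epsilon_\ell:=\sup_xP\big(V(z_\ell)-V(x)<a\ell\big)\to0\qquad(\ell\to\infty).\tag{21}$$
Suppose $|\Pi_\ell|\le e^{-2a\ell}$, which has probability tending to 1. Then the event in (21) implies $|x-X^{(\ell)}|\le e^{-a\ell}(1+|x|)$. Once $e^{-a\ell}\le1/2$, this gives $1+|x|\le2(1+|X^{(\ell)}|)$, and so
$$|x-X_0|\le|X_0-X^{(\ell)}|+2e^{-a\ell}(1+|X^{(\ell)}|).$$
The right side does not depend on $x$ and tends to 0 a.s. The distribution function of $X_0$ is uniformly continuous, so (21) follows.

*Escape at linear speed.* Choose $b>0$ with $E(L-b)^+\le a/8$. Then fix $\ell$ with $(a+b)\epsilon_\ell\le a/8$. Split the first $m$ steps into blocks of length $\ell$ and a remainder. Call a full block *bad* if the increment of $V(z_j)$ across it is less than $a\ell$, and let $N_m$ be the number of bad blocks. Applying (20) on the bad blocks and on the remainder gives
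$$V(z_m)\ge am-(a+b)\ell(N_m+1)-\sum_{j=1}^m(L_j-b)^+.$$

Given the past of the chain, each block is bad with probability at most $\epsilon_\ell$. By Azuma's inequality, $(a+b)\ell N_m\le am/4$ except with exponentially small probability, uniformly in $x$. By (18), the last sum is at most $am/4$ except with small probability. When both bounds hold and $m$ is large,
$$V(z_m)\ge am/2-(a+b)\ell>\log(1+r_m),$$
so $x\notin I_m$. ∎

### 4.3 The brackets

Let $y^-$ and $y^+$ be the smaller and the larger of the values of $H(\cdot,\varepsilon_0)$ at the endpoints of $I_m$. By monotonicity and (19), $y^-\le y_0\le y^+$ outside an event of small probability.

Suppose $y^-\le s<y^+$. Then $I_m$ is not a single point, and it contains the finite endpoint of the half-line $\{x:H(x,\varepsilon_0)\le s\}$. That endpoint depends only on $s$ and $\varepsilon_0$, and $\varepsilon_0$ is independent of $I_m$. By Lemma 7, $\sup_sP(y^-\le s<y^+)$ is small.

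Shifting these brackets gives brackets for $Y_0=(y_0,\dots,y_{-d+1})$ that depend on the last $m+d$ innovations. Replacing $m$ by $m-d$ preserves smallness, and the values $m\le d$ are absorbed into the constant. So (1) holds with small $\delta(m)$, and Theorem 2 applies. ∎

## 5. Proof of Theorem 1(c)

Let $W_k\ge3$ be i.i.d. with
$$P(W_0>w)=(3/w)^\mu(\log3/\log w)^2\qquad(w\ge3),$$
so that $EW_0^\mu<\infty$. Let $\varepsilon_k=\pm e^{W_k}$, with independent fair signs. Consider the GARCH(1,1) model
$$y_k=\sigma_k\varepsilon_k,\qquad \sigma_k^2=1+\alpha y_{k-1}^2+\tfrac12\sigma_{k-1}^2.$$
Here $c(z)=\frac12+\alpha z^2$ and $g=1$, so $EL^\mu<\infty$. By dominated convergence we may fix $\alpha>0$ with $E\log c(\varepsilon_0)<0$.

Fix $x>0$ with $q:=P(-x<y_0\le x)>0$, and let $\ell_k=\lfloor k^{1/\mu}/\log k\rfloor$. The probabilities $P(W_k>\ell_k)$ are of order $k^{-1}(\log k)^{\mu-2}$, which is not summable. So almost surely $W_k>\ell_k$ for infinitely many $k$. For such $k$, if $k$ is large and $1\le j\le\ell_k$, then
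$$y_{k+j}^2\ge\sigma_{k+j}^2\ge\alpha2^{1-j}e^{2\ell_k}>x^2.$$
Hence $R(x,t)-R(-x,t)$ changes by exactly $-q\ell_k$ between $t=k$ and $t=k+\ell_k$.

For any Kiefer process, the corresponding increment is centered Gaussian with variance $O(\ell_k)$. By the Borel–Cantelli lemma it is almost surely $O(\sqrt{\ell_k\log k})=o(\ell_k)$. Thus $\mathcal E(2k)\ge q\ell_k/5$ infinitely often, which proves the first assertion.

For GARCH(1,1) with Gaussian innovations, $1\{y_k\le0\}=1\{\varepsilon_k\le0\}$. So $2R(0,\cdot)$ is a simple random walk and $2K(0,\cdot)$ is a standard Brownian motion. By Bártfai's theorem [1], an i.i.d. random walk can be approximated by a Brownian motion with almost sure error $o(\log T)$ only if its steps are Gaussian. This proves the second assertion. ∎
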